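\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\title{The max-sliced Wasserstein distance at and below four moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove sharp, dimension-free estimates on the max-sliced Wasserstein distance $\SW_2(\mu_m,\mu)$ between the law of a random vector $X\in\R^d$ and its empirical measure, assuming only that the marginals of $X$ are bounded in $L_q$ for some $q>2$. For $q=4$ and $m\geq d$ we obtain
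\[
\E\,\SW_2^2(\mu_m,\mu)\leq c\left(\frac{\E\max_{i\leq m}\|X_i\|_2^2}{m}+\sqrt{\frac{d+\log m}{m}}\right).
\]
Bartl and Mendelson expected that no logarithm is needed at $q=4$. We show that this is true when $d\geq\log m$ and false when $d\ll\log m$.

The proof also removes the logarithmic factor from Tikhomirov's estimate on the sample covariance matrix for all $2<q\leq4$, and thus gives the non-asymptotic Bai--Yin rate under exactly four moments. When $\|X\|_2\leq C\sqrt d$, any $q>2$ suffices for that rate and for the rate $(d/m)^{1/4}$ in $\SW_2$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A sample whose size is proportional to the dimension is far too small to approximate a measure on $\R^d$ in the Wasserstein distance. It may still approximate all the one-dimensional marginals of that measure at once. This article is about the accuracy of that approximation when the measure has very few moments.

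Let $X\in\R^d$ be distributed according to $\mu$, let $X_1,\dots,X_m$ be independent copies of $X$, and put $\mu_m=\frac1m\sum_{i=1}^m\delta_{X_i}$. Write $\mu^\theta$ for the law of $\inr{X,\theta}$ and $F_{\mu^\theta}$ for its distribution function, and similarly for $\mu_m$. The \emph{max-sliced Wasserstein distance} is
\begin{equation}\label{eq:def.SW}
\SW_2(\mu_m,\mu)=\sup_{\theta\in S^{d-1}}\mathcal W_2(\mu_m^\theta,\mu^\theta)
=\sup_{\theta\in S^{d-1}}\left(\int_0^1\left(F^{-1}_{\mu_m^\theta}(u)-F^{-1}_{\mu^\theta}(u)\right)^2du\right)^{1/2}.
\end{equation}
It controls the coordinate distribution of every vector $(\inr{X_i,\theta})_{i=1}^m$. Indeed, if $\sharp$ denotes the non-decreasing rearrangement and $\lambda_i^\theta=m\int_{(i-1)/m}^{i/m}F^{-1}_{\mu^\theta}(u)\,du$, then by Jensen's inequality
\begin{equation}\label{eq:coordinates}
\sup_{\theta\in S^{d-1}}\frac1m\sum_{i=1}^m\left|\inr{X_i,\theta}^\sharp-\lambda_i^\theta\right|^2\leq\SW_2^2(\mu_m,\mu).
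\end{equation}
Two more quantities appear throughout:
\[
\rho_m=\sup_{\theta\in S^{d-1}}\left|\frac1m\sum_{i=1}^m\inr{X_i,\theta}^2-\E\inr{X,\theta}^2\right|
\qquad\text{and}\qquad
M_m=\max_{i\leq m}\|X_i\|_2 .
\]

Suppose for the moment that $X$ is centred and isotropic, with marginals bounded by $L$ in $L_q$. The main theorem of Bartl and Mendelson \cite{BM} states that for $c_1d/m\leq\Delta\leq c_0$, with probability at least $1-\exp(-c_2\Delta m)$,
\begin{equation}\label{eq:BM}
\SW_2^2(\mu_m,\mu)\leq c(q,L)
\begin{cases}
\rho_m+\sqrt\Delta&\text{if }q>4,\\
\rho_m+\sqrt\Delta\,\log^2(1/\Delta)&\text{if }q=4.
\end{cases}
\end{equation}
They expected the logarithm at $q=4$ to be unnecessary. To use \eqref{eq:BM} one needs an estimate on $\rho_m$, and the best one known is due to Tikhomirov \cite{Tik}: if $q>2$ and $m\geq2d$, then with probability at least $1-1/d$,
\begin{equation}\label{eq:Tik}
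\rho_m\leq c(q,L)\left(\frac{M_m^2}{m}+\left(\frac dm\right)^{1-2/q}\log^4\frac md+\left(\frac dm\right)^{1-2/\min\{q,4\}}\right).
\end{equation}
Both estimates lose a logarithm at $q=4$, both depend on the ambient dimension, and \eqref{eq:BM} says nothing for $q<4$.

\begin{tcolorbox}
\begin{Question}
What is the correct estimate on $\SW_2(\mu_m,\mu)$ for each $q>2$? Which of the logarithms are real, and what should replace the dimension?
\end{Question}
\end{tcolorbox}

We do not require $X$ to be centred or isotropic, or to satisfy any norm equivalence.

\begin{Assumption}\label{ass}
There are $q>2$, $L>0$ and $r\geq1$ such that
\[
\sup_{\theta\in S^{d-1}}\|\inr{X,\theta}\|_{L_q}\leq L
\qquad\text{and}\qquad
\left(\E\|X\|_2^q\right)^{1/q}\leq L\sqrt r .
\]
\end{Assumption}

By Minkowski's inequality in $L_{q/2}$, the first condition implies the second with $r=d$. For the same reason, if $\Sigma=\E XX^T$ and $\|\inr{X,\theta}\|_{L_q}\leq L_0\|\inr{X,\theta}\|_{L_2}$ for every $\theta$, then one may take $L=L_0\|\Sigma\|_{\rm op}^{1/2}$ and $r={\rm trace}(\Sigma)/\|\Sigma\|_{\rm op}$, the effective rank of $\Sigma$. Set
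\[
\omega_q(\Delta,m)=
\begin{cases}
\sqrt\Delta&\text{if }q>4,\\[2pt]
\sqrt{\Delta+\frac{\log(e/\Delta)}{m}}&\text{if }q=4,\\[2pt]
\Delta^{1-2/q}&\text{if }2<q<4.
\end{cases}
\]

\begin{tcolorbox}
\begin{Theorem}\label{thm:main}
For every $q>2$ there is a constant $c=c(q)$ such that the following holds. Let $X$ satisfy Assumption \ref{ass} and let $r/m\leq\Delta\leq1$.
\begin{enumerate}
\item[(a)] With probability at least $1-\exp(-\Delta m)$,
\[
\SW_2^2(\mu_m,\mu)\leq c\left(\rho_m+L^2\omega_q(\Delta,m)\right).
\]
\item[(b)] With probability at least $1-1/(\Delta m)$,
\[
\SW_2^2(\mu_m,\mu)\leq c\left(\frac{M_m^2}{m}+L^2\omega_q(\Delta,m)\right).
\]
The same inequality holds with expectations taken on both sides.
\end{enumerate}
\end{Theorem}
\end{tcolorbox}

At $q=4$ the multiplicative logarithm in \eqref{eq:BM} has become an additive term that does not involve the dimension. It disappears as soon as $\Delta m\geq\log(e/\Delta)$, and so for all $\Delta\geq d/m$ when $d\geq\log(em)$. In particular, if $m\geq d\geq\log(em)$, $\|X\|_2\leq(md)^{1/4}$ and the marginals are bounded in $L_4$, then $\SW_2(\mu_m,\mu)\leq c(L)(d/m)^{1/4}$ with probability at least $1-1/d$.

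Part (b) cannot be deduced from part (a) and \eqref{eq:Tik} when $q\leq4$. Its proof gives an estimate on $\rho_m$ in which no logarithm remains.

\begin{Theorem}\label{thm:cov}
Let $X$ satisfy Assumption \ref{ass} and let $m\geq r$. With probability at least $1-1/r$,
\[
\rho_m\leq c(q)\left(\frac{M_m^2}{m}+L^2\left(\frac rm\right)^{1-2/\min\{q,4\}}\right),
\]
and the same inequality holds with expectations taken on both sides.
\end{Theorem}

For $q>4$, results of this kind follow the work in \cite{ALPT,MP} and are due to Tikhomirov \cite{Tik} in the isotropic case. Versions with the effective rank are due to Abdalla and Zhivotovskiy \cite{AZ}; see also \cite{JMSW}. The range $2<q\leq4$ is new. The case $q=4$ is the non-asymptotic form of the Bai--Yin theorem \cite{BY}. Its lower tail was known (see, e.g., \cite{Oli}), while the two-sided estimate is a question that goes back to Vershynin \cite{Ver} and is listed as open in \cite{AZ}, even for isotropic vectors.

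\subsubsection*{On the optimality of Theorem \ref{thm:main}}

We show in Section \ref{sec:lower} that $\omega_q$ in part (a) is of the right order for every $q>2$, up to the constant in the exponent of the probability. The power of $\Delta$ is attained on events on which $\rho_m=0$. For $q=4$ and every $d\leq m$, there is an isotropic vector for which, with probability at least $1/2$,
\[
\SW_2^2(\mu_m,\mu)\geq c\sqrt{\frac{\log m}{m}}
\qquad\text{while}\qquad
\rho_m+\frac{M_m^2}{m}\leq C\sqrt{\frac dm}.
\]
Thus the expectation expressed in \cite{BM} is correct when $d\geq\log m$ and fails when $d\ll\log m$. The term $M_m^2/m$ in part (b) is necessary for every $X$. Finally, for $q=4$ and $m\geq d\geq2$, Theorem \ref{thm:cov} is sharp for \emph{every} isotropic vector:
\begin{equation}\label{eq:two.sided}
c\left(\frac{\E M_m^2}{m}+\sqrt{\frac dm}\right)\leq\E\rho_m\leq C\left(\frac{\E M_m^2}{m}+L^2\sqrt{\frac dm}\right).
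\end{equation}
One question on optimality, concerning $\SW_2$ at constant confidence, is left open. It is stated in Section \ref{sec:variations}.

\subsubsection*{Why four moments are not the real threshold}

The Bai--Yin theorem suggests that the rate $\sqrt{d/m}$ calls for four moments of the marginals. In fact, integrability of the marginals can be traded for integrability of the norm.

\begin{Theorem}\label{thm:norm}
Let $q>2$, assume that $\sup_{\theta\in S^{d-1}}\|\inr{X,\theta}\|_{L_q}\leq L$, and set $M=(\E M_m^2)^{1/2}$. Then for every $m\geq1$,
\[
\E\,\SW_2^2(\mu_m,\mu)+\E\rho_m\leq c(q)\left(\frac{M^2}{m}+\frac{L}{\sqrt m}\int_0^M\PP(\|X\|_2>t)^{\frac12-\frac1q}\,dt\right).
\]
In particular, if $\|X\|_2\leq R$ almost surely, the right-hand side is at most $c(q)(R^2/m+RL/\sqrt m)$.
\end{Theorem}

Hence, if $\|X\|_2\leq C\sqrt d$ and $m\geq d$, then $\E\,\SW_2(\mu_m,\mu)\leq c(d/m)^{1/4}$ and $\E\rho_m\leq c\sqrt{d/m}$ for any $q>2$. For $q<4$ this is better than \eqref{eq:Tik} by a power of $d/m$.

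The closest earlier dimension-free estimate on $\SW_2$ is due to Boedihardjo \cite{Boe}; see also \cite{HRW}. For a symmetric $X$ with $\|X\|_2\leq R$ and the symmetrized empirical measure, he bounds $\E\,\SW_2^2$ by a multiple of
\[
\frac{R^2\log m}{m}+R\|\Sigma\|_{\rm op}^{1/2}\sqrt{\frac{\log m}{m}},
\]
in analogy with Rudelson's inequality \cite{Rud} for $\rho_m$. Those logarithms cannot be removed in general \cite{Boe}. Theorem \ref{thm:norm} shows that they vanish once the $L_2$ norm of the marginals is replaced by an $L_q$ norm with $q>2$.

\subsection{Highlights of the argument}

The proof in \cite{BM} rests on a VC-type estimate for half-spaces. Such estimates involve the dimension, and in general they must lose a logarithm \cite{KL}. Instead, we bound $\SW_2^2$ by the supremum of the empirical process indexed by the functions $\phi(\inr{\cdot,\theta})$ with $|\phi'(t)|\leq|t|$. Reductions of this type are standard; see \cite{BL,Boe}. As in \cite{Bou,ALPT,MP,Tik,AZ}, we then treat moderate and large values of $\inr{X_i,\theta}$ separately. There are three ingredients.

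\emph{Reflection.} For moderate values we use the variational (PAC-Bayesian) method of Catoni and Giulini \cite{CG}, which was applied to sample covariance matrices in \cite{Oli,Zhi,AZ}. That method replaces $\theta$ by a gaussian perturbation of it, and so it smooths $\phi$. Here $\phi$ is an arbitrary locally Lipschitz function, and the smoothing error is too large. We use the perturbation only to predict the size of $\inr{X_i,\theta}$, through an exact identity. After that, the complexities of $\phi$ and of $\theta$ add up, by the product chaining argument of \cite{Boe}. This is why the logarithm at $q=4$ is additive.

\emph{Greedy approximation.} For large values we approximate $\theta$ by a short integer combination of the sample points, using matching pursuit \cite{MZ}. Independence is then restored as in sample compression arguments \cite{FW}; for a recent use of compression in a related problem, see \cite{BIK}. This step replaces Tikhomirov's sparsifying lemma and colouring argument. It is efficient because the squares of the errors made at all the steps add up to $O(M_m^2)$.

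\emph{Shells.} The greedy step loses a small power of the aspect ratio. We therefore split the sample according to $\|X_i\|_2$. The critical shell contains only about $r$ points, so nothing is lost there, and the contributions of the other shells decay geometrically.

\section{Theorems \ref{thm:main}, \ref{thm:cov} and \ref{thm:norm} --- Proofs}\label{sec:proofs}

In this section $C,C_1,\dots$ denote constants that depend at most on $q$ and may change from one appearance to the next. The Euclidean unit ball is $B_2^d$. By homogeneity we take $L=1$, so that $\E|\inr{X,\theta}|^q\leq1$ for $\theta\in B_2^d$. All the classes of functions below are pointwise separable, so there are no measurability issues.

\subsection{Preliminary estimates}

For $0\leq a\leq b\leq\infty$, let $\Phi_{a,b}$ be the set of locally Lipschitz functions $\phi\colon\R\to\R$ with $\phi(0)=0$ and $|\phi'(t)|\leq|t|\one_{\{a\leq|t|\leq b\}}$ almost everywhere. For a set of functions $\Psi$ put
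\[
D(\Psi)=\sup_{\theta\in B_2^d}\sup_{\phi\in\Psi}\left|\frac1m\sum_{i=1}^m\phi(\inr{X_i,\theta})-\E\phi(\inr{X,\theta})\right|,
\]
and write $D_{a,b}=D(\Phi_{a,b})$, or $D_{a,b}(X)$ when the vector has to be specified. These quantities are subadditive in two ways. First, $D_{a,b}\leq D_{a,t}+D_{t,b}$ for $a\leq t\leq b$. Second, since $\phi(0)=0$, for every countable Borel partition $(A_j)$ of $\R^d\setminus\{0\}$,
\begin{equation}\label{eq:subadditive}
D_{a,b}(X)\leq\sum_jD_{a,b}\left(X\one_{\{X\in A_j\}}\right).
\end{equation}

\begin{Lemma}\label{lem:reduction}
We have $\SW_2^2(\mu_m,\mu)\leq4D_{0,\infty}$ and $\rho_m\leq2D_{0,\infty}$.
\end{Lemma}

\begin{proof}
The second claim holds because $t^2/2\in\Phi_{0,\infty}$. For the first, note that $(x-y)^2\leq4|\int_x^y|t|\,dt|$ for all $x,y\in\R$. By \eqref{eq:def.SW} and Fubini's theorem,
\[
\mathcal W_2^2(\mu_m^\theta,\mu^\theta)\leq4\int_\R|t|\,|F_{\mu^\theta}(t)-F_{\mu_m^\theta}(t)|\,dt=4\int\phi\,d(\mu_m^\theta-\mu^\theta),
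\]
where $\phi(0)=0$ and $\phi'(t)=|t|\,{\rm sgn}(F_{\mu^\theta}(t)-F_{\mu_m^\theta}(t))$.
\end{proof}

For $a>0$ define
\[
\phi_a(t)=\tfrac12\min\{t^2,a^2\},\qquad\psi_a(t)=\tfrac12(t^2-a^2)_+,\qquad
S_a=\sup_{\theta\in B_2^d}\frac1m\sum_{i=1}^m\psi_a(\inr{X_i,\theta}).
\]
Then $\phi_a\in\Phi_{0,a}$, $\psi_a\in\Phi_{a,\infty}$ and $\phi_a+\psi_a=t^2/2$. Every $\phi\in\Phi_{a,\infty}$ satisfies $|\phi|\leq\psi_a$, and $\E\psi_a(\inr{X,\theta})\leq a^{2-q}/2$. Therefore
\begin{equation}\label{eq:D.vs.S}
D_{a,\infty}\leq S_a+\tfrac12a^{2-q}\qquad\text{and}\qquad\E D_{a,\infty}\leq2\E S_a.
\end{equation}

We use Talagrand's concentration inequality in the form given by Bousquet \cite{Bous}; see also \cite[Theorem 12.5]{BLM}. Let $\mathcal F$ be a class of functions with $|f|\leq B/2$ and $\E f(X)^2\leq\sigma^2$, and let $Z=\sup_{f\in\mathcal F}|\sum_{i=1}^m(f(X_i)-\E f(X))|$. Then for $\lambda\geq0$,
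\[
\log\E e^{\lambda(Z-\E Z)}\leq(2B\,\E Z+m\sigma^2)B^{-2}(e^{\lambda B}-1-\lambda B).
\]
In particular,
\begin{equation}\label{eq:mgf}
\log\E e^{\lambda Z}\leq3\lambda\E Z+\lambda^2m\sigma^2\qquad\text{for }0\leq\lambda\leq1/B,
\end{equation}
and by Markov's inequality, with probability at least $1-e^{-u}$,
\begin{equation}\label{eq:deviation}
Z\leq3\E Z+2\sigma\sqrt{mu}+Bu.
\end{equation}

\subsection{Localization by reflection}

Fix $0\leq a\leq h\leq b<\infty$ with $h>0$, and set
\[
\eta(t)=\max\{h,\min\{|t|,b\}\},\qquad w(s)=\eta(2s)\one_{\{2|s|>a\}}.
\]
Let $g$ be a standard gaussian variable that is independent of $X$. For $\beta>0$ put
\[
Y_\theta=\inr{X,\theta}+\beta^{-1/2}\|X\|_2\,g,\qquad
U=\sup_{\theta\in B_2^d}\E\,w(Y_\theta)^2\|X\|_2^2,\qquad
V=\sup_{\theta\in B_2^d}\E\,w(Y_\theta)^4 .
\]

\begin{Theorem}\label{thm:local}
Let either $\Psi=\Phi_{a,b}$ and $\Lambda=\log(eb/h)$, or $\Psi=\{\phi\}$ for a single $\phi\in\Phi_{a,b}$ and $\Lambda=0$. Then, for an absolute constant $C$,
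\[
\E D(\Psi)\leq C\left(\sqrt{\frac Um}+\sqrt{\frac{V(\beta+\Lambda)}{m}}+\frac{b^2\beta}{m}\right).
\]
\end{Theorem}

\begin{proof}
\emph{Step 1: the identity.} Let $\chi(u)=\min\{1,(u-\frac12)_+\}$, so that $\chi(1+v)+\chi(1-v)=1$ for all $v\in\R$. Define
\[
F_\phi(t,s)=\phi(t)\chi(s/t)\quad\text{for }t\neq0,\qquad F_\phi(0,s)=0.
\]
Let $\gamma_\theta$ be the gaussian measure on $\R^d$ with mean $\theta$ and covariance $\beta^{-1}{\rm Id}$. If $y\sim\gamma_\theta$ and $\inr{x,\theta}\neq0$, then $\inr{x,y}/\inr{x,\theta}$ is symmetric about $1$. Hence, for all $x$ and $\theta$,
\[
\phi(\inr{x,\theta})=2\int F_\phi(\inr{x,\theta},\inr{x,y})\,d\gamma_\theta(y).
\]
It follows that
\begin{equation}\label{eq:reflection}
mD(\Psi)\leq2\sup_{\theta\in B_2^d}\int Z(y)\,d\gamma_\theta(y),
\end{equation}
where
\[
Z(y)=\sup_{v\in B_2^d,\,\phi\in\Psi}\left|\sum_{i=1}^m\Big(F_\phi(\inr{X_i,v},\inr{X_i,y})-\E F_\phi(\inr{X,v},\inr{X,y})\Big)\right|.
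\]

\emph{Step 2: regularity.} Set $\|\phi\|_*=\sup_t|\phi(t)|/\eta(t)^2$. If $\phi\in\Phi_{a,b}$, then $|\phi'(t)|\leq\min\{|t|,b\}$ and $|\phi(t)|\leq\frac12\min\{|t|,b\}^2$, so $\|\phi\|_*\leq\frac12$. Moreover, $F_\phi(t,s)=0$ unless $a<|t|<2|s|$, and in that range $\eta(t)\leq w(s)$. Since $\chi'(s/t)\neq0$ only when $|s/t|\leq\frac32$, for almost every $t$ in that range,
\[
|\partial_tF_\phi(t,s)|\leq|\phi'(t)|+\frac{3|\phi(t)|}{2|t|}\leq2w(s).
\]
Thus, for $\phi,\psi\in\Phi_{a,b}$,
\begin{equation}\label{eq:increments}
|F_\phi(t,s)|\leq\tfrac12w(s)^2,\qquad
|F_\phi(t,s)-F_\psi(t',s)|\leq2w(s)|t-t'|+w(s)^2\|\phi-\psi\|_* .
\end{equation}

Next, let $0<\eps\leq1$, $t_0=0$ and $t_{k+1}=\min\{b,t_k+\eps\eta(t_k)\}$. This sequence reaches $b$ within $C\eps^{-1}\log(eb/h)$ steps. If $\phi\in\Phi_{a,b}$ and $t\in[t_k,t_{k+1}]$, then $|\phi(\pm t)-\phi(\pm t_k)|\leq\eps\eta(t)^2$, and $\phi$ is constant on each component of $\{|t|\geq b\}$. So the numbers $\phi(\pm t_k)/\eta(t_k)^2\in[-\frac12,\frac12]$, recorded with accuracy $\eps$, determine $\phi$ up to $3\eps$ in $\|\cdot\|_*$. The logarithm of the corresponding covering number is at most $C\eps^{-1}\log(e/\eps)\log(eb/h)$. By Dudley's entropy bound, Talagrand's functional satisfies
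\begin{equation}\label{eq:gamma}
\gamma_2(\Psi,\|\cdot\|_*)\leq C\sqrt\Lambda ,
\end{equation}
which is trivially true for a single function as well.

\emph{Step 3: a fixed $y$.} Let $w_i=w(\inr{X_i,y})$ and let $g_1,\dots,g_m$ be independent standard gaussian variables, independent of the sample. Conditionally on the sample, consider the gaussian process
\[
G_{v,\phi}=\sum_{i=1}^mg_iF_\phi(\inr{X_i,v},\inr{X_i,y}),\qquad(v,\phi)\in B_2^d\times\Psi .
\]
It vanishes at $v=0$. By \eqref{eq:increments}, its canonical metric is at most $d_1(v,v')+d_2(\phi,\psi)$, where
\[
d_1(v,v')=2\Big(\sum_iw_i^2\inr{X_i,v-v'}^2\Big)^{1/2},\qquad d_2(\phi,\psi)=\Big(\sum_iw_i^4\Big)^{1/2}\|\phi-\psi\|_* .
\]
Generic chaining along products of admissible sequences gives
\[
\E_g\sup|G_{v,\phi}|\leq C\left(\gamma_2(B_2^d,d_1)+\gamma_2(\Psi,d_2)\right).
\]
By the majorizing measures theorem \cite{Tal},
\[
\gamma_2(B_2^d,d_1)\leq C\,\E_g\Big\|\sum_ig_iw_iX_i\Big\|_2\leq C\Big(\sum_iw_i^2\|X_i\|_2^2\Big)^{1/2}.
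\]
Put $U(y)=\E\,w(\inr{X,y})^2\|X\|_2^2$ and $V(y)=\E\,w(\inr{X,y})^4$. Gaussian symmetrization \cite{LT}, \eqref{eq:gamma} and Jensen's inequality show that $\E Z(y)\leq C(\sqrt{mU(y)}+\sqrt{m\Lambda V(y)})$. By \eqref{eq:mgf} and \eqref{eq:increments}, for $0<\lambda\leq b^{-2}$,
\[
\log\E e^{\lambda Z(y)}\leq H(y):=C\lambda\left(\sqrt{mU(y)}+\sqrt{m\Lambda V(y)}\right)+\lambda^2mV(y).
\]

\emph{Step 4: averaging over $y$.} For $\theta\in B_2^d$, the relative entropy of $\gamma_\theta$ with respect to $\gamma_0$ is $\beta\|\theta\|_2^2/2\leq\beta/2$. By the Donsker--Varadhan inequality,
\[
\sup_{\theta\in B_2^d}\int(\lambda Z-H)\,d\gamma_\theta\leq\frac\beta2+\log\int e^{\lambda Z-H}\,d\gamma_0 ,
\]
and the expectation of the last term is non-positive by Jensen's inequality and Step 3. If $y\sim\gamma_\theta$ is independent of $X$, then $(X,\inr{X,y})$ has the same law as $(X,Y_\theta)$. Hence $\int U(y)\,d\gamma_\theta\leq U$ and $\int V(y)\,d\gamma_\theta\leq V$, and by \eqref{eq:reflection},
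\[
m\,\E D(\Psi)\leq\frac\beta\lambda+C\left(\sqrt{mU}+\sqrt{m\Lambda V}\right)+2\lambda mV .
\]
It remains to choose $\lambda=\min\{b^{-2},\sqrt{\beta/(mV)}\}$.
\end{proof}

The first application concerns the moderate values.

\begin{Corollary}\label{cor:moderate}
Let $X$ satisfy Assumption \ref{ass} with $L=1$ and $r\leq m$. Set $\Delta=r/m$ and $\tau=\Delta^{-1/q}$. Then
\[
\E D_{0,\tau}\leq C\omega_q(\Delta,m)\qquad\text{and}\qquad\E D(\{\phi_\tau\})\leq C\Delta^{1-2/\min\{q,4\}},
\]
and both estimates hold without the expectation with probability at least $1-e^{-2r}$.
\end{Corollary}

\begin{proof}
We apply Theorem \ref{thm:local} with $\beta=r$, so that $\|Y_\theta\|_{L_q}\leq1+\|g\|_{L_q}\leq C$.

If $q=4$, take $a=0$, $h=1$ and $b=\tau$. Then $w(s)\leq1+2|s|$, so $V\leq C$, and $U\leq Cr$ by the Cauchy--Schwarz inequality. Since $b^2\beta/m=\sqrt\Delta$ and $\log(e\tau)\leq\log(e/\Delta)$, both estimates in expectation follow.

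Let $q\neq4$. The choice $a=0$, $h=b=1$ gives $\E D_{0,1}\leq C\sqrt\Delta$. For $t\geq1$ take $a=t$ and $h=b=2t$. Then $w(s)=2t\one_{\{2|s|>t\}}$ and $\PP(2|Y_\theta|>t)\leq Ct^{-q}$. Thus $V\leq Ct^{4-q}$, and by H\"older's inequality $U\leq Crt^{4-q}$. Therefore
\[
\E D_{t,2t}\leq C\left(t^{2-q/2}\sqrt\Delta+t^2\Delta\right).
\]
Summing over $t=2^k\leq\tau$, $k\geq0$, gives $\E D_{0,\tau}\leq C\Delta^{1-2/\min\{q,4\}}$, and $D(\{\phi_\tau\})\leq D_{0,\tau}$.

Finally, if $\phi\in\Phi_{0,\tau}$ then $|\phi|\leq\tau^2/2$ and $\E\phi(\inr{X,\theta})^2\leq\tau^{(4-q)_+}$. By \eqref{eq:deviation} with $u=2r$, each of the two suprema exceeds three times its expectation by at most $C(\tau^{(4-q)_+/2}\sqrt\Delta+\tau^2\Delta)\leq C\Delta^{1-2/\min\{q,4\}}$, with the stated probability.
\end{proof}

\subsection{Greedy approximation and the largest coordinates}

For $v\in\R^d$, let $t_\ell(v)$ be the $\ell$-th largest of the numbers $|\inr{X_i,v}|$, $i\leq m$. The next theorem says that all the vectors $(t_\ell(\theta))_{\ell\leq m}$ lie below one polynomial envelope, up to an error whose Euclidean norm is of the order of $M_m$.

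\begin{Theorem}\label{thm:greedy}
Let $2<p<q$. There is $K=K(p,q)$ such that the following holds. Let $X_1,\dots,X_m$ be independent, not necessarily identically distributed, with $\E|\inr{X_i,\theta}|^q\leq1$ for all $i$ and $\theta\in B_2^d$. Then with probability at least $1-\frac1{2m}$,
\[
\sup_{\theta\in B_2^d}\sum_{\ell=1}^m\left(t_\ell(\theta)-K\left(\frac m\ell\right)^{1/p}\right)_+^2\leq KM_m^2 .
\]
\end{Theorem}

\begin{proof}
Put $\alpha=q/p-1$, $\eps=\min\{\frac12,\frac\alpha6\}$ and $n_\ell=\lfloor\eps\ell\rfloor$. For $0\leq n\leq m$ let
\[
\mathcal Z_n=\left\{z\in\mathbb Z^m:|{\rm supp}(z)|\leq n,\ \|z\|_1\leq\sqrt{nm}\right\},
\]
and for $z\in\mathbb Z^m$ write $v_z=\sum_iz_iX_i$.

\emph{Step 1: the good event.} We claim that for $K_0^q=32e(10/\eps)^{3\eps}$, with probability at least $1-\frac1{2m}$,
\begin{equation}\label{eq:good}
t_\ell(v_z)\leq K_0\left(\frac m\ell\right)^{1/p}\|v_z\|_2\qquad\text{for all }\ell\leq m\text{ and }z\in\mathcal Z_{n_\ell}.
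\end{equation}
This is trivial when $n_\ell=0$. Fix $\ell$ with $n=n_\ell\geq1$, and note that then $\ell\geq6/\alpha$. Choosing a set of size $n$ that contains the support, then the signs, and then the absolute values, we have
\[
|\mathcal Z_n|\leq\binom mn2^n\binom{\lfloor\sqrt{nm}\rfloor+n}{n}\leq\left(\frac{10m}{n}\right)^{3n/2}\leq\left(\frac{10m}{\eps\ell}\right)^{3\eps\ell/2}.
\]
If the inequality in \eqref{eq:good} fails for a given $z$, then at least $k=\ell-n\geq\ell/2$ indices $i\notin{\rm supp}(z)$ satisfy $|\inr{X_i,v_z}|>K_0(m/\ell)^{1/p}\|v_z\|_2$. Condition on $(X_i)_{i\in{\rm supp}(z)}$, which determines $v_z$. By independence and Markov's inequality, the probability of failure is at most
\[
\binom mk\left(K_0^{-q}\left(\frac\ell m\right)^{q/p}\right)^k\leq\left(2eK_0^{-q}\left(\frac\ell m\right)^\alpha\right)^{\ell/2}.
\]
By the union bound over $\mathcal Z_n$, \eqref{eq:good} fails for this $\ell$ with probability at most $4^{-\ell}(\ell/m)^{\alpha\ell/4}\leq4^{-\ell}\ell/m$. The claim follows because $\sum_{\ell\geq1}\ell4^{-\ell}=4/9$.

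\emph{Step 2: matching pursuit.} Fix a sample that satisfies \eqref{eq:good}. Write $R=M_m$, which we may assume to be positive, and let $\theta_0=\theta\in B_2^d$. Given $\theta_s$, choose $i_s$ that maximizes $|\inr{X_i,\theta_s}|$ and denote the maximum by $c_s$. Set
\[
k_s=\left\lfloor\frac{c_s\sqrt m}{R}\right\rfloor,\qquad
\theta_{s+1}=\theta_s-{\rm sgn}(\inr{X_{i_s},\theta_s})\frac{k_s}{R\sqrt m}X_{i_s}.
\]
Since $c_s\geq k_sR/\sqrt m$ and $\|X_{i_s}\|_2\leq R$,
\[
\|\theta_{s+1}\|_2^2\leq\|\theta_s\|_2^2-\frac{2k_sc_s}{R\sqrt m}+\frac{k_s^2}{m}\leq\|\theta_s\|_2^2-\frac{k_s^2}{m}.
\]
Therefore $\|\theta_s\|_2\leq1$ for every $s$, $\sum_sk_s^2\leq m$, and
\begin{equation}\label{eq:energy}
\sum_{s=0}^{m-1}c_s^2\leq\frac{R^2}{m}\sum_{s=0}^{m-1}(k_s+1)^2\leq4R^2 .
\end{equation}
By the Cauchy--Schwarz inequality $\sum_{s<n}k_s\leq\sqrt{nm}$, so $\theta-\theta_n=v_z/(R\sqrt m)$ for some $z\in\mathcal Z_n$. The inequality in \eqref{eq:good} is homogeneous in $v_z$, and $\|\theta-\theta_n\|_2\leq2$. Taking $n=n_\ell$, we obtain
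\[
t_\ell(\theta)\leq\max_i|\inr{X_i,\theta_{n_\ell}}|+t_\ell(\theta-\theta_{n_\ell})\leq c_{n_\ell}+2K_0\left(\frac m\ell\right)^{1/p}.
\]
The sequence $(n_\ell)_{\ell\leq m}$ takes values in $\{0,\dots,m-1\}$, each at most $2/\eps$ times. By \eqref{eq:energy}, $\sum_\ell c_{n_\ell}^2\leq8R^2/\eps$, and one may take $K=\max\{2K_0,8/\eps\}$.
\end{proof}

From now on $p=(q+2)/2$. We need Theorem \ref{thm:greedy} for vectors that vanish with high probability.

\begin{Corollary}\label{cor:greedy}
Let $\PP(X\neq0)\leq\pi$ for some $0<\pi\leq1$, set $W=\pi^{-1/q}$ and let $a>0$.
\begin{enumerate}
\item[(i)] If $\pi m\geq1$, then with probability at least $1-\frac1{8\pi m}$, \ $S_a\leq C(M_m^2/m+W^{p-q}a^{2-p})$.
\item[(ii)] If $\|X\|_2\leq R$ almost surely, then $\E S_a\leq C(R^2/m+W^{p-q}a^{2-p})$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(i) We may write $X_i=\zeta_iX_i'$, where all the variables are independent, $\zeta_i$ is $\{0,1\}$-valued with mean $\pi$, and $X_i'$ has the law $\pi^{-1}(\mu-(1-\pi)\delta_0)$. The marginals of $X_i'$ are bounded by $W$ in $L_q$. Let $N=\lceil8\pi m\rceil\leq9mW^{-q}$. Then
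\[
\PP\Big(\sum_i\zeta_i>N\Big)\leq\left(\frac{e\pi m}{N}\right)^N\leq e^{-8\pi m}\leq\frac1{16\pi m}.
\]
Condition on $(\zeta_i)$ with $\sum_i\zeta_i\leq N$. Apply Theorem \ref{thm:greedy} to the vectors $X_i'/W$ with $\zeta_i=1$, completed by zeros to a list of length $N$. Set $b_\ell=KW(N/\ell)^{1/p}$. Outside an event of probability at most $\frac1{2N}\leq\frac1{16\pi m}$, we have $\sum_\ell(t_\ell(\theta)-b_\ell)_+^2\leq KM_m^2$ for every $\theta\in B_2^d$.

Suppose that $t_\ell(\theta)>a$. Then either $t_\ell(\theta)\leq2(t_\ell(\theta)-b_\ell)_+$, or $t_\ell(\theta)\leq2b_\ell$. In the latter case $b_\ell>a/2$, that is, $\ell<k:=N(2KW/a)^p$. Since $p>2$,
\[
mS_a\leq2KM_m^2+2\sum_{\ell\leq k}b_\ell^2\leq C\left(M_m^2+W^2N^{2/p}k^{1-2/p}\right)\leq C\left(M_m^2+NW^pa^{2-p}\right).
\]

(ii) If $\pi m<1$, then $\E S_a\leq\pi R^2\leq R^2/m$. Otherwise, let $Z=mS_a$ and let $Z_i$ be the same supremum with the $i$-th summand removed. Then $0\leq Z-Z_i\leq R^2$ and $\sum_i(Z-Z_i)\leq Z$, so ${\rm Var}(Z)\leq R^2\E Z$ by the Efron--Stein inequality. Hence $\E Z\leq{\rm Med}(Z)+\sqrt{2R^2\E Z}$, which gives $\E Z\leq2\,{\rm Med}(Z)+2R^2$. The median is bounded by part (i).
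\end{proof}

\subsection{A single shell}

We now combine the two methods for a bounded vector. It is important that the logarithm in the next statement involves only the ratio $a/W$.

\begin{Proposition}\label{prop:shell}
Let $\|X\|_2\leq R$ almost surely, let $\PP(X\neq0)\leq\pi$ for some $0<\pi\leq1$, and set $W=\pi^{-1/q}$. Then for every $a\geq W$,
\begin{equation}\label{eq:shell.1}
\E D_{a,\infty}\leq C\log^2\left(\frac{ea}{W}\right)\left(\frac{Ra^{1-q/2}}{\sqrt m}+\frac{R^2}{m}\right).
\end{equation}
Moreover,
\begin{equation}\label{eq:shell.2}
\E D_{0,\infty}\leq C\left(\frac{R\pi^{1/2-1/q}}{\sqrt m}+\frac{R^2}{m}\right).
\end{equation}
\end{Proposition}

\begin{proof}
Write $\ell(t)=\log(et/W)$. We first show that for $t\geq W$,
\begin{equation}\label{eq:level}
\E D_{t,2t}\leq C\ell(t)\left(\frac{Rt^{1-q/2}}{\sqrt m}+\frac{R^2}{m}\right).
\end{equation}
If $t\geq R$, then $D_{t,2t}=0$. Otherwise, apply Theorem \ref{thm:local} to the window $[t,2t]$, with $h=2t$ and $\beta=32qR^2\ell(t)/t^2\geq1$. For $\theta\in B_2^d$,
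\[
\PP(2|Y_\theta|>t)\leq\PP\left(|\inr{X,\theta}|>\frac t4\right)+\pi\,\PP\left(|g|>\frac{t\sqrt\beta}{4R}\right)
\leq4^qt^{-q}+2\pi e^{-q\ell(t)}\leq Ct^{-q}.
\]
Thus $U\leq CR^2t^{2-q}$, $V\beta\leq CR^2\ell(t)t^{2-q}$ and $(2t)^2\beta\leq CR^2\ell(t)$, which proves \eqref{eq:level}.

Set $A=Ra^{1-q/2}/\sqrt m$ and $B=R^2/m$, so that $a^{2-q}=A^2/B$. Let $J\geq0$ be the smallest integer for which
\[
W^{p-q}(2^Ja)^{2-p}=2^{-J(p-2)}\left(\frac aW\right)^{q-p}\frac{A^2}{B}\leq B .
\]
Then $J\leq C(\ell(a)+\log_+(A/B))$. By \eqref{eq:D.vs.S} and Corollary \ref{cor:greedy}(ii), $\E D_{2^Ja,\infty}\leq CB$. Adding \eqref{eq:level} for $t=2^ja$, $0\leq j<J$, gives
\[
\E D_{a,\infty}\leq CB+C\sum_{j<J}(\ell(a)+j)\left(2^{j(1-q/2)}A+B\right)\leq C\ell(a)A+C(\ell(a)+J)^2B .
\]
Since $B\log_+^2(A/B)\leq CA$, this proves \eqref{eq:shell.1}.

Finally, $D_{0,W}=D_{0,b}$ for $b=\min\{W,R\}$. Apply Theorem \ref{thm:local} to the window $[0,b]$ with $h=b$ and $\beta=1$. Here $w(Y_\theta)\leq b\one_{\{X\neq0\}}$, so $U,V\leq R^2W^2\pi$ and $\E D_{0,W}\leq C(RW\sqrt{\pi/m}+R^2/m)$. As $W\sqrt\pi=W^{1-q/2}=\pi^{1/2-1/q}$, \eqref{eq:shell.2} follows from \eqref{eq:shell.1} with $a=W$.
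\end{proof}

\subsection{Summing over the shells}

Let $M=(\E M_m^2)^{1/2}$, and for $j\geq0$ put
\[
R_j=2^{1-j}M,\qquad X^{(j)}=X\one_{\{R_j/2<\|X\|_2\leq R_j\}},\qquad X^{\rm out}=X\one_{\{\|X\|_2>2M\}}.
\]
By Markov's inequality $\PP(M_m>2M)\leq\frac14$. Considering the disjoint events on which $X_i$ is the only sample point of norm larger than $2M$, we see that $M^2\geq\frac34m\,\E\|X^{\rm out}\|_2^2$. Since $|\phi(t)|\leq t^2/2$ for $\phi\in\Phi_{0,\infty}$, it follows that $\E D_{0,\infty}(X^{\rm out})\leq2M^2/m$. By \eqref{eq:subadditive}, for every $a\geq0$,
\begin{equation}\label{eq:shells}
\E D_{a,\infty}(X)\leq\frac{2M^2}{m}+\sum_{j\geq0}\E D_{a,\infty}(X^{(j)}).
\end{equation}
The marginals of each $X^{(j)}$ are bounded by $1$ in $L_q$, and $\sum_jR_j^2\leq6M^2$.

\begin{Proposition}\label{prop:large}
Let $X$ satisfy Assumption \ref{ass} with $L=1$ and $r\leq m$. Set $\tau=(m/r)^{1/q}$ and $\kappa=\tau^{2-q}=(r/m)^{1-2/q}$. Then
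\begin{enumerate}
\item[(i)] $\E D_{\tau,\infty}\leq C(\E M_m^2/m+\kappa)$;
\item[(ii)] with probability at least $1-\frac1{4r}$, \ $D_{\tau,\infty}\leq C(M_m^2/m+\kappa)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $R_*=\sqrt r\,\tau$, so that $R_*^2/m=\kappa$.

(i) By Markov's inequality, Proposition \ref{prop:shell} applies to $X^{(j)}$ with
\[
\pi_j=\min\left\{1,\left(\frac{2\sqrt r}{R_j}\right)^q\right\},\qquad W_j=\max\left\{1,\frac{R_j}{2\sqrt r}\right\}.
\]
Set $u_j=R_j/(2R_*)$. If $u_j\leq1$, then $u_j\tau\leq W_j\leq\tau$, and \eqref{eq:shell.1} with $a=\tau$ gives
\[
\E D_{\tau,\infty}(X^{(j)})\leq C\log^2(e/u_j)\,(u_j+u_j^2)\,\kappa .
\]
The $u_j$ form a geometric progression with ratio $\frac12$, so these terms add up to at most $C\kappa$. If $u_j>1$, then $\pi_j^{1/2-1/q}\leq\tau^{1-q/2}=\sqrt\kappa\leq R_j/\sqrt m$, and \eqref{eq:shell.2} gives $\E D_{\tau,\infty}(X^{(j)})\leq CR_j^2/m$. Now use \eqref{eq:shells}.

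(ii) Let $b=r^{1/4}\tau$. We bound $D_{b,\infty}$ and $D_{\tau,b}$ separately.

The value of $S_b$ does not change if $X$ is replaced by $X\one_{\{\|X\|_2>b\}}$. Corollary \ref{cor:greedy}(i) applies to that vector with $\pi=\min\{1,(\sqrt r/b)^q\}$. Here $\pi m\geq r$ and $W\geq b/\sqrt r$. Since $q-p=(q-2)/2$,
\[
W^{p-q}b^{2-p}\leq r^{(q-2)/4}b^{2-q}=\kappa .
\]
By \eqref{eq:D.vs.S}, $D_{b,\infty}\leq C(M_m^2/m+\kappa)$ with probability at least $1-\frac1{8r}$.

Next, let $R=2^jR_*$ for an integer $j\geq0$, and put $X^R=X\one_{\{\|X\|_2\leq R\}}$. Part (i), applied to $X^R$, shows that $\E D_{\tau,b}(X^R)\leq CR^2/m$. Every $\phi\in\Phi_{\tau,b}$ satisfies $|\phi|\leq b^2/2$ and $\E\phi(\inr{X^R,\theta})^2\leq b^2\kappa$. Apply \eqref{eq:deviation} with $u=4^{j+1}\sqrt r$. Since $b^2u=4R^2$ and $\kappa\leq R^2/m$, we obtain
\[
D_{\tau,b}(X^R)\leq\frac{CR^2}{m}\qquad\text{for all }R=2^jR_*,\ j\geq0,
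\]
outside an event of probability at most $\sum_{j\geq0}\exp(-4^{j+1}\sqrt r)\leq\frac1{8r}$. Choose the smallest such $R$ with $R\geq M_m$, so that $R^2\leq4M_m^2+R_*^2$. For this $R$ the samples of $X$ and of $X^R$ coincide, and for $\phi\in\Phi_{\tau,b}$,
\[
\left|\E\phi(\inr{X,\theta})-\E\phi(\inr{X^R,\theta})\right|\leq\E\psi_\tau(\inr{X,\theta})\leq\kappa .
\]
Hence $D_{\tau,b}(X)\leq C(M_m^2/m+\kappa)$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:cov} and \ref{thm:norm}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assumption \ref{ass} remains true when $r$ is increased, so we may take $r=\Delta m$. Let $\tau$ and $\kappa$ be as in Proposition \ref{prop:large}, and note that $\kappa\leq\omega_q(\Delta,m)$. By Lemma \ref{lem:reduction}, it suffices to bound $D_{0,\infty}\leq D_{0,\tau}+D_{\tau,\infty}$.

For (a), the identity $\psi_\tau=t^2/2-\phi_\tau$ shows that $S_\tau\leq\frac12\rho_m+D_{0,\tau}+\frac12\kappa$. By \eqref{eq:D.vs.S},
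\[
D_{0,\infty}\leq2D_{0,\tau}+\tfrac12\rho_m+\kappa ,
\]
and Corollary \ref{cor:moderate} completes the proof. For (b), combine Corollary \ref{cor:moderate} with Proposition \ref{prop:large}. The exceptional probability is at most $e^{-2r}+\frac1{4r}\leq\frac1r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cov}]
Since $t^2/2=\phi_\tau+\psi_\tau$, we have $\rho_m\leq2D(\{\phi_\tau\})+2D_{\tau,\infty}$. The claim follows from the single-function estimate in Corollary \ref{cor:moderate} and from Proposition \ref{prop:large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Apply \eqref{eq:shell.2} to $X^{(j)}$ with $\pi_j=\PP(\|X\|_2>R_j/2)$, ignoring the indices for which $\pi_j=0$. By monotonicity,
\[
R_j\pi_j^{1/2-1/q}\leq4\int_{R_j/4}^{R_j/2}\PP(\|X\|_2>t)^{1/2-1/q}\,dt ,
\]
and the intervals $(R_j/4,R_j/2]$ partition $(0,M]$. Now use \eqref{eq:shells} with $a=0$, and Lemma \ref{lem:reduction}.
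\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $c$, $C$ and their indexed versions are positive absolute constants.

\subsubsection*{The logarithm at $q=4$}

The example spreads the fourth moment of one marginal evenly over about $\log m$ scales. The errors made at the different scales add up in $\mathcal W_2^2$, whereas they largely cancel in $\rho_m$.

\begin{Proposition}\label{prop:log}
For every $m\geq C_0$ and $1\leq d\leq m$ there is a symmetric, isotropic $X\in\R^d$ with $\sup_{\theta\in S^{d-1}}\E\inr{X,\theta}^4\leq3$ for which, with probability at least $1/2$,
\[
\SW_2^2(\mu_m,\mu)\geq c\sqrt{\frac{\log m}{m}}\qquad\text{and}\qquad\rho_m+\frac{M_m^2}{m}\leq C\sqrt{\frac dm}.
\]
\end{Proposition}

\begin{proof}
Let $K=\lfloor\frac15\log_2m\rfloor$ and $p_k=16^{-k}/K$ for $1\leq k\leq K$. Let $\xi$ be symmetric, with $\PP(\xi=2^k)=p_k$ and with the remaining mass placed at $\pm x_0$. Since $2\sum_kp_k\leq2\sum_k4^kp_k\leq\frac23$, there is $x_0\in(0,1]$ for which $\E\xi^2=1$. Then $\E\xi^4\leq3$ and $\xi^2\leq m^{2/5}$. Let $X=(\xi,G)$, where $G$ is an independent standard gaussian vector in $\R^{d-1}$. This vector is isotropic and its marginals have fourth moment at most $3$. Also,
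\[
\E M_m^2\leq m^{2/5}+C(d+\log m)\leq C\sqrt{dm}.
\]
By Theorem \ref{thm:cov} and Markov's inequality, the second assertion holds with probability at least $3/4$.

Let $\nu$ be the law of $\xi$ and let $\nu_m$ be its empirical measure. Neither of them charges the intervals $I_k=(2^{k-1},2^k)$. The set of $u$ for which $F_\nu^{-1}(u)$ and $F_{\nu_m}^{-1}(u)$ lie on opposite sides of $I_k$ has measure $|\nu_m([2^k,\infty))-P_k|$, where $P_k=\nu([2^k,\infty))$. The squared distance between two points is at least the sum of the squared lengths of the intervals $I_k$ that separate them. Therefore
\[
\SW_2^2(\mu_m,\mu)\geq\mathcal W_2^2(\nu_m,\nu)\geq Z:=\sum_{k=1}^K4^{k-1}\left|\nu_m([2^k,\infty))-P_k\right| .
\]
We have $1/m\leq p_k\leq P_k\leq1/2$. A binomial variable with variance $\sigma^2\geq1/2$ has fourth central moment at most $5\sigma^4$, so by H\"older's inequality its mean absolute deviation is at least $\sigma/\sqrt5$. It follows that
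\[
\E Z\geq c\sum_{k=1}^K4^k\sqrt{\frac{p_k}{m}}=c\sqrt{\frac Km}.
\]
Replacing $\xi_i$ by $\xi_i'$ changes $Z$ by at most $\max\{\xi_i^2,\xi_i'^2\}/(3m)$, so ${\rm Var}(Z)\leq1/m$ by the Efron--Stein inequality. Thus $Z\geq\frac12\E Z$ with probability at least $1-C/K$, which exceeds $3/4$ if $C_0$ is large enough.
\end{proof}

\subsubsection*{The dependence on $\Delta$}

\begin{Proposition}\label{prop:Delta}
Let $q>2$, $m\geq4$ and $0<\Delta\leq1/16$, and assume that $\Delta m$ is an integer. There is a symmetric random variable $X$ with $\E X^2=1$ and $\E|X|^q\leq2$ such that, with probability at least $c_1\exp(-c_2\Delta m)$,
\[
\rho_m=0\qquad\text{and}\qquad\mathcal W_2^2(\mu_m,\mu)\geq c_3\Delta^{1-2/\min\{q,4\}}.
\]
\end{Proposition}

\begin{proof}
For $q\geq4$ we use the example from \cite[Section 3]{BM}. If $X$ is a symmetric sign, then $\rho_m=0$ and $\mathcal W_2^2(\mu_m,\mu)=2|\frac1m\sum_iX_i|$. The claim is the standard lower bound on the binomial tail.

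For $q<4$, set $k=\Delta m$ and $\tau=\Delta^{-1/q}\geq2$. Let $X$ be symmetric, with $|X|=\tau$ with probability $\Delta$ and $|X|=x_0$ otherwise, where $x_0\in(0,1]$ is chosen so that $\E X^2=1$. Then $\E|X|^q\leq2$. Consider the event that exactly $k$ sample points equal $\tau$ and none equals $-\tau$. Its probability is
\[
2^{-k}\binom mk\left(\frac km\right)^k\left(1-\frac km\right)^{m-k}\geq2^{-k}e^{-k}.
\]
On that event $\rho_m=0$. Moreover, $\mu_m$ is supported in $[-1,\infty)$ while $\mu$ has mass $\Delta/2$ at $-\tau$. Hence $\mathcal W_2^2(\mu_m,\mu)\geq\frac\Delta2(\tau-1)^2\geq\frac18\Delta^{1-2/q}$.
\end{proof}

Propositions \ref{prop:log} and \ref{prop:Delta} account for all the terms in $\omega_q$. Note that the logarithmic term matters only when $\Delta m\leq\log(e/\Delta)$, and then $\log(e/\Delta)$ is of the order of $\log m$.

\subsubsection*{Estimates that hold for every vector}

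Let $X$ satisfy Assumption \ref{ass}, and let $\theta$ be the direction of the longest sample point. Then $F^{-1}_{\mu_m^\theta}=M_m$ on $(1-\frac1m,1)$. By H\"older's inequality, the $L_2$ norm of $F^{-1}_{\mu^\theta}$ on that interval is at most $Lm^{1/q-1/2}$. Hence
\[
\frac{M_m^2}{m}\leq2\,\SW_2^2(\mu_m,\mu)+2L^2m^{2/q-1}.
\]
Since $m^{2/q-1}\leq\omega_q(\Delta,m)$, the term $M_m^2/m$ in Theorem \ref{thm:main}(b) cannot be reduced.

\begin{proof}[Proof of \eqref{eq:two.sided}]
The upper bound is Theorem \ref{thm:cov}. For the lower bound, let $A_i=X_iX_i^T-{\rm Id}$ and let $(\eps_i)$ be independent symmetric signs. By symmetrization, $2m\,\E\rho_m\geq\E\|\sum_i\eps_iA_i\|_{\rm op}$. On the one hand, $\E M_m^2\geq d\geq2$, and so
\[
\E\Big\|\sum_i\eps_iA_i\Big\|_{\rm op}\geq\E\max_i\|A_i\|_{\rm op}\geq\E M_m^2-1\geq\tfrac12\E M_m^2 .
\]
On the other hand, $\|\cdot\|_{\rm op}\geq d^{-1/2}\|\cdot\|_{\rm HS}$ and $\E\|A_i\|_{\rm HS}\geq d-\sqrt d\geq d/4$. By the Kahane--Khintchine and Cauchy--Schwarz inequalities,
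\[
\E\Big\|\sum_i\eps_iA_i\Big\|_{\rm op}\geq\frac{c}{\sqrt d}\,\E\Big(\sum_i\|A_i\|_{\rm HS}^2\Big)^{1/2}\geq\frac{c}{\sqrt{dm}}\sum_i\E\|A_i\|_{\rm HS}\geq\frac c4\sqrt{dm}.\qedhere
\]
\end{proof}

\section{Variations and an open question}\label{sec:variations}

\subsubsection*{Uniform estimation by the empirical mean}

The proofs of Theorems \ref{thm:main} and \ref{thm:norm} bound $D_{0,\infty}$, and not only $\SW_2^2$. Thus, with the same errors and on the same events, the plain empirical mean estimates $\E\phi(\inr{X,\theta})$ simultaneously for all $\theta\in B_2^d$ and all locally Lipschitz $\phi$ with $|\phi'(t)|\leq|t|$.

\subsubsection*{The largest coordinates}

The sums of the largest coordinates are the central object in \cite{ALPT,MP,Tik,AZ}. For them we obtain the following estimate, which has no logarithmic loss.

\begin{Corollary}
Let $X$ satisfy Assumption \ref{ass} and let $s$ be an integer with $r\leq s\leq m$. With probability at least $1-\frac1{4s}$,
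\[
\sup_{\theta\in S^{d-1}}\max_{|I|=s}\sum_{i\in I}\inr{X_i,\theta}^2\leq c(q)\left(M_m^2+L^2s\left(\frac ms\right)^{2/q}\right).
\]
\end{Corollary}

\begin{proof}
Take $L=1$ and apply Proposition \ref{prop:large}(ii) with $r=s$. The left-hand side is at most $s\tau^2+2mS_\tau$. Moreover, $S_\tau\leq D_{\tau,\infty}+\kappa$ and $m\kappa=s\tau^2=s(m/s)^{2/q}$.
\end{proof}

\subsubsection*{Estimates with constant probability}

Suppose that $X$ is isotropic, its marginals are bounded in $L_q$, and $\|X\|_2\leq C\sqrt d$. By Theorem \ref{thm:norm}, both $\E\rho_m$ and $\E\,\SW_2^2(\mu_m,\mu)$ are at most of order $\sqrt{d/m}$ when $m\geq d$. For $\rho_m$ this is sharp, by the lower bound in \eqref{eq:two.sided}, which uses only isotropy. For $\SW_2^2$, Proposition \ref{prop:Delta} shows that the order $\sqrt{d/m}$ is attained with probability $\exp(-cd)$. We have not determined whether it can be attained with constant probability when $d$ and $m/d$ are both large. The constant-probability example in \cite{BM} does not decide this, because it relies on a sample point of norm $(md)^{1/4}$.

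\end{document}
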